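\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
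\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\mathrm{na}}
\newcommand{\up}{\uparrow}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}

\title{Prescribed scalar curvature in a K\"ahler class and shifted \(K\)-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that test configurations determine which functions occur as scalar curvatures in a fixed K\"ahler class. This gives a Kazdan--Warner theorem for K\"ahler classes, together with the optimal lower, upper and \(L^p\) bounds for the scalar curvature, for all \(1\leq p\leq\infty\).
\end{abstract}

\maketitle

\section{Introduction}

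\subsection{Scalar curvature and \(K\)-stability}

Let \(X\) be a compact connected K\"ahler manifold of dimension \(n\geq1\), and let \(\alpha\) be a K\"ahler class with average scalar curvature \(s\). Fujiki and Donaldson identified the scalar curvature with a moment map for the group of Hamiltonian diffeomorphisms \cite{Fuj92,Don97}. In this picture \(\alpha\) plays the role of an orbit of the complexified group, and the Yau--Tian--Donaldson conjecture asks when the image of this orbit contains the constant \(s\). After the estimates of Chen--Cheng \cite{CC21} and the work of Li, Boucksom--Jonsson, Darvas--Zhang, Mesquita-Piccione and Witt Nystr\"om \cite{Li22,BJ25,DZ25,MP24,MPWN25}, Trusiani proved that \(\alpha\) contains a unique constant scalar curvature K\"ahler (cscK) metric exactly when it is uniformly \(K\)-stable \cite{Tru26a,Tru26b}.

When the image misses \(s\), one can ask for its distance from \(s\). Donaldson bounded \(L^p\)-norms of \(S(\omega)-s\) from below by normalized Futaki invariants, and conjectured that the \(L^2\) bound is sharp \cite{Don05}. Xia proved a version of this conjecture for weak metrics and geodesic rays \cite{Xia21}, and Hisamoto recently proved it for polarized manifolds \cite{His26}. Related work on the Calabi energy, destabilizing rays and semistable manifolds appears in \cite{LW26,Zha26,TZ26}.

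\subsection{Positive and prescribed scalar curvature}

Sha asked when the image contains a positive function. For \(s>0\) he characterized the existence of a positive scalar curvature (PSC) metric in \(\alpha\) by the coercivity of \(M+sJ\), where \(M\) is the Mabuchi functional and \(J\) is Aubin's functional \cite{Sha26a}; other lower bounds are treated variationally in \cite{SW26}. In \cite{Sha26b} he introduced a threshold \(\sigma(X,\alpha)\), built from the quantized Mabuchi slopes of test configurations, and proved that a PSC metric exists if and only if \(\sigma(X,\alpha)>0\).

In Riemannian geometry, positivity is one part of a complete answer: Kazdan and Warner described all the functions that are scalar curvatures on a given closed manifold \cite{KW75a,KW75b}. We give such a description inside a K\"ahler class. There is no assumption on the sign of \(s\), on the rationality of \(\alpha\), or on the automorphisms of \(X\).

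\subsection{Main results}

Put \(V=\alpha^n\) and \(m_\omega=\omega^n/V\). For a function \(g\) on a probability space, let \(\bar g\) be its mean and let \(g^\up\) be the nondecreasing function on \((0,1)\) with the same distribution. The scalar curvature \(S(\omega)\) is always rearranged with respect to \(m_\omega\). Let \(\cQ\) be the set of bounded nondecreasing functions on \((0,1)\) with mean \(s\).

A K\"ahler test configuration \(\cT\) has a non-Archimedean Mabuchi invariant \(M(\cT)\), which is the Donaldson--Futaki invariant when the central fibre is reduced. It also has a Duistermaat--Heckman measure, which we record by the nondecreasing function \(\lambda_\cT\) on \((0,1)\) having this distribution. Then \(J(\cT)=\sup\lambda_\cT-\bar\lambda_\cT\). For \(q\in\cQ\), define
\begin{equation}\label{eq:Fq}
        F_q(\cT):=M(\cT)+\int_0^1\bigl(q(r)-s\bigr)\lambda_\cT(r)\,dr .
\end{equation}
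We call \((X,\alpha)\) \emph{\(q\)-semistable} if \(F_q(\cT)\geq0\) for all \(\cT\), and \emph{uniformly \(q\)-stable} if \(F_q(\cT)\geq\delta J(\cT)\) for some \(\delta>0\) and all \(\cT\). For \(q\equiv s\) these are \(K\)-semistability and uniform \(K\)-stability. Sha's shift \(M+sJ\) is the limit in which \(q\geq0\) concentrates at \(r=1\).

Fix a K\"ahler form \(\omega\in\alpha\). A function \(f\in C^\infty(X)\) is \emph{realized} by a K\"ahler form \(\omega'\in\alpha\) if there is a diffeomorphism \(\Phi\), isotopic to the identity, such that
\[
        \Phi^*\omega'=\omega,\qquad S(\omega')\circ\Phi=f .
\]
Thus the realized functions form the image of the complexified orbit under the moment map. A \emph{Killing potential} is a real function whose Hamiltonian vector field is holomorphic. We call \(\omega'\) \emph{aligned} if it has a nonconstant Killing potential \(h\) such that
\[
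        \bigl(S(\omega')(x)-S(\omega')(y)\bigr)\bigl(h(x)-h(y)\bigr)\geq0
        \qquad\text{for all }x,y\in X .
\]
An extremal metric with nonconstant scalar curvature is an example.

\begin{theorem}\label{thm:main}
Let \(f\in C^\infty(X)\) be nonconstant with \(\int_Xf\,dm_\omega=s\), and let \(q=f^\up\). The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \((X,\alpha)\) is uniformly \(q\)-stable;
\item \(f\) is realized by a K\"ahler metric without nonconstant Killing potentials;
\item \(f\) is realized by a K\"ahler metric which is not aligned.
\end{enumerate}
\end{theorem}

Suppose that \(X\) has no nonzero holomorphic vector field with a zero, or that \(f\) is not invariant under any nontrivial Hamiltonian circle action. Then no aligned metric realizes \(f\), so \(f\) is realized if and only if \((X,\alpha)\) is uniformly \(f^\up\)-stable. In general the aligned metrics have to be excluded (Remark \ref{rem:aligned}). For constant \(f\), the corresponding statement is Trusiani's theorem. The closure of the image has a description with no exceptions.

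\begin{corollary}\label{cor:closure}
A smooth function \(f\) with \(\int_Xf\,dm_\omega=s\) is a limit of realized functions, in \(C^0\) or equivalently in \(C^\infty\), if and only if \((X,\alpha)\) is \(f^\up\)-semistable. Moreover, \((X,\alpha)\) is \(K\)-semistable if and only if every nonconstant smooth function with mean \(s\) is realized.
\end{corollary}

Since \(F_q\) is affine in \(q\), the closure of the image is cut out by linear inequalities on the rearrangement, as in the convexity theorems for moment maps \cite{Kir84,BFR93}. If we drop the condition \(\Phi^*\omega'=\omega\), only the range of \(f\) matters, and again no exceptions occur. This is our Kazdan--Warner theorem.

\begin{theorem}\label{thm:KW}
Let \(a<s<b\). The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\alpha\) contains a K\"ahler metric with \(a<S<b\);
\item there is \(\delta>0\) such that every K\"ahler test configuration satisfies
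\[
        M(\cT)+\min_{c\in\R}\int_0^1\bigl[(b-s)(\lambda_\cT-c)_++(s-a)(c-\lambda_\cT)_+\bigr]\,dr
        \geq\delta J(\cT);
\]
\item \(\alpha\) contains a K\"ahler metric with \(\min S=a\) and \(\max S=b\);
\item every \(f\in C^\infty(X)\) with \(\min f=a\) and \(\max f=b\) equals \(S(\omega')\circ\Phi\) for a K\"ahler form \(\omega'\in\alpha\) and a diffeomorphism \(\Phi\) isotopic to the identity.
\end{enumerate}
\end{theorem}

Our third theorem computes the optimal bounds for the scalar curvature.

\begin{theorem}\label{thm:bounds}
For each row of Table \ref{tab:dual},
\[
        \inf_{\omega'\in\alpha}\nu(\omega')
        =\sup_{J(\cT)>0}\frac{\max\{-M(\cT),0\}}{\nu^\vee(\cT)} .
\]
\end{theorem}

\begin{table}[htbp]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}ll@{}}
\toprule
Deviation \(\nu(\omega')\) & Size \(\nu^\vee(\cT)\) of the test configuration\\
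\midrule
\(s-\min_XS(\omega')\) & \(J(\cT)=\sup\lambda_\cT-\bar\lambda_\cT\)\\
\(\max_XS(\omega')-s\) & \(J^-(\cT):=\bar\lambda_\cT-\inf\lambda_\cT\)\\
\(\|S(\omega')-s\|_{L^p(m_{\omega'})}\) & \(\min_c\|\lambda_\cT-c\|_{L^{p'}}\)\\
\(\min_c\|S(\omega')-c\|_{L^p(m_{\omega'})}\) & \(\|\lambda_\cT-\bar\lambda_\cT\|_{L^{p'}}\)\\
\bottomrule
\end{tabular}
\medskip
\caption{Dual pairs. Here \(1\leq p\leq\infty\) and \(1/p+1/p'=1\).}
\label{tab:dual}
\end{table}

The last two rows prove Donaldson's conjecture for every exponent and every K\"ahler class; the polarized case with \(p=2\) is Hisamoto's theorem. The first row contains the PSC criterion of \cite{Sha26b}, and the second gives its counterpart for negative scalar curvature.

\begin{corollary}\label{cor:psc}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(s>0\), then \(\sup_{\omega'\in\alpha}\min_XS(\omega')=\min\{\sigma(X,\alpha),s\}\). The class contains a PSC metric if and only if \(M(\cT)+sJ(\cT)\geq\delta J(\cT)\) for some \(\delta>0\) and all \(\cT\).
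\item If \(s<0\), the class contains a metric of negative scalar curvature if and only if \(M(\cT)+|s|J^-(\cT)\geq\delta J^-(\cT)\) for some \(\delta>0\) and all \(\cT\).
\end{enumerate}
\end{corollary}

\subsection{Method and relation to earlier work}

Part (i) of Corollary \ref{cor:psc} is within reach of the variational method of \cite{Sha26a,SW26} combined with \cite{Tru26b}. That method rests on the convexity of \(M+cJ\) for \(c\geq0\) and produces lower bounds. To control the whole distribution of \(S\), we instead solve an equation \(S(\omega_u)-s=G(u)\), in which \(G(u)\) has controlled distribution and is arranged in nearly the same order as the terminal velocity of the geodesic from \(0\) to \(u\).

The closest precedent is Hisamoto's solution of the \(d_2\)-proximal equation \cite{His26}, which uses the same twisted continuity path and Leray--Schauder theory, coupled with \(\eps\)-geodesics. Our \(G(u)\) is a smooth approximate selection, bounded independently of \(u\), so the Chen--Cheng estimates apply directly. Rearrangement invariant actions on the space of potentials were studied by Lempert \cite{Lem22}, and a finite-dimensional duality resembling Theorem \ref{thm:bounds} is due to Hirai \cite{Hir25}. The passage from geodesic rays to test configurations rests on \cite{Tru26b} and on the log discrepancy models of \cite{DZ25}; see \cite{His26,DZ26} for related approximation results. The last step follows the idea of Kazdan--Warner of combining approximation by diffeomorphisms with a local solvability theorem.

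We leave two questions open. We do not decide whether uniformity can be replaced by strict positivity on test configurations, although it can on geodesic rays (Proposition \ref{prop:rays}); for constant \(q\), see \cite{Liu26,TZ26}. We also do not decide which boundary functions are realized by aligned metrics.

\section{Preliminaries}

\subsection{Energy functionals}

We take \(dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\), \(\Ric(\omega)=-dd^c\log\omega^n\) and \(S(\omega)=\tr_\omega\Ric(\omega)\). The convention of \cite{Sha26b} rescales \(S\), \(s\) and \(\sigma\) by a common factor. Write \(\omega_u=\omega+dd^cu\), \(m_u=m_{\omega_u}\), \(\tr_u=\tr_{\omega_u}\) and \(\Delta_u=\tr_udd^c\). Let \(\cH\) and \(\cH_{C^2}\) be the spaces of smooth and of \(C^2\) functions with \(\omega_u>0\). Let \((\cE^1,d_1)\) be the completion of \(\cH\), let \(E\) be the Monge--Amp\`ere energy normalized by \(E(c)=c\), and put \(\cE^1_0=\{E=0\}\). Geodesics are always psh geodesics. The energy \(E\) is affine along them and \(1\)-Lipschitz, and \(d_1(u,v)=E(u)-E(v)\) exactly when \(v\leq u\) \cite{Dar15}.

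For a smooth closed real \((1,1)\)-form \(\chi\), let \(\bar\chi\) be the mean of \(\tr_u\chi\). Let \(\cJ_\chi\) be the functional vanishing at \(0\) with differential \((\tr_u\chi-\bar\chi)m_u\). The Mabuchi functional is \(M=\Ent-\cJ_{\Ric(\omega)}\), where \(\Ent(u)\geq0\) is the entropy of \(m_u\) relative to \(m_\omega\). We use the standard inequalities
\begin{gather}
        \cJ_\omega\geq J/n,\qquad |\cJ_\chi|\leq C(J+1),\qquad
        |J(u)-\sup u+E(u)|\leq C,\label{eq:standard}\\
        C^{-1}J(u)-C\leq d_1(0,u)\leq CJ(u)+C\qquad(u\in\cE^1_0).\label{eq:d1J}
\end{gather}
Let \(\xi_{u,v}\) denote the initial velocity of the geodesic \([0,1]\to\cE^1\) from \(u\) to \(v\). We need four further results.

\begin{enumerate}[label=\textup{(A\arabic*)}]
\item \(M\) is lower semicontinuous and geodesically convex on \(\cE^1\), its sublevel sets meet closed balls in compact sets, and pointwise \(d_1\)-limits of geodesics are geodesics \cite{BB17,BBEGZ19,BDL17}.

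\item If \(u\in\cH\) and \(v\in\cE^1\), then \(d_1(u,v)=\int_X|\xi_{u,v}|\,dm_u\) \cite{Dar15}, \cite[Lemma 3.4]{BDL20}.

\item If moreover \(\chi\) is K\"ahler and \(\kappa\geq0\), then \cite{BB17}, \cite[Lemma 3.3]{BDL20}
\[
        (M+\kappa\cJ_\chi)(v)-(M+\kappa\cJ_\chi)(u)
        \geq-\int_X\bigl(S(\omega_u)-s-\kappa(\tr_u\chi-\bar\chi)\bigr)\xi_{u,v}\,dm_u .
\]

\item Suppose that \(u\in\cH\) solves \(S(\omega_u)=\tr_u\theta+g\), with \(\theta\) a smooth closed real \((1,1)\)-form. For each \(p<\infty\), the norms \(\|u-\sup u\|_{W^{4,p}}\) and \(\|\log(\omega_u^n/\omega^n)\|_{W^{2,p}}\) are bounded in terms of \((X,\omega)\), \(p\), \(\|\theta\|_{C^0}\), \(\|g\|_{C^0}\) and an upper bound for \(\Ent(u)\) \cite{CC21}.
\end{enumerate}

\subsection{Rearrangements}

For an integrable function \(g\) on a nonatomic standard probability space with measure \(m\), and \(0<r<1\), set
\begin{equation}\label{eq:Gamma}
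\begin{split}
        \Gamma_r(g):=\int_r^1(g^\up-\bar g)
        &=\sup_{m(B)=1-r}\int_B(g-\bar g)\,dm\\
        &=\min_{c\in\R}\int\bigl[r(g-c)_++(1-r)(c-g)_+\bigr]\,dm .
\end{split}
\end{equation}
This is sublinear in \(g\), additive on nondecreasing functions on \((0,1)\), and concave in \(r\). It tends to \(0\) at both endpoints and has maximum \(\frac12\|g-\bar g\|_1\). We write \(g\prec g'\) if \(\Gamma_r(g)\leq\Gamma_r(g')\) for all \(r\). This is the Hardy--Littlewood--P\'olya majorization of \(g-\bar g\) by \(g'-\bar g'\). The function \(\e(r):=\operatorname{sgn}(r-\frac12)\) has \(\Gamma_r(\e)=\min\{r,1-r\}\), so
\begin{equation}\label{eq:sandwich}
        \tfrac12\|g-\bar g\|_1\,\e\prec g\prec2\|g\|_\infty\,\e .
\end{equation}
For nondecreasing functions \(q\) and \(\lambda\), with \(q\) bounded and \(\lambda\) integrable, integration by parts gives
\begin{equation}\label{eq:pairing}
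        \langle q,\lambda\rangle:=\int_0^1(q-\bar q)\lambda\,dr
        =\int_0^1\Gamma_r(\lambda)\,dq(r)=\int_0^1\Gamma_r(q)\,d\lambda(r).
\end{equation}
Hence the pairing is monotone for \(\prec\) in each argument, and \eqref{eq:sandwich} gives
\begin{equation}\label{eq:pairing-bounds}
        \tfrac14\|q-\bar q\|_1\|\lambda-\bar\lambda\|_1
        \leq\langle q,\lambda\rangle
        \leq\|q-\bar q\|_\infty\|\lambda-\bar\lambda\|_1 .
\end{equation}
The Hardy--Littlewood inequality states that \(\int(g-\bar g)h\,dm\leq\langle g^\up,h^\up\rangle\), with equality after a suitable rearrangement of \(g\). The map \(g\mapsto g^\up\) preserves order and does not increase \(L^1\) or \(L^\infty\) distances.

\subsection{Velocities of geodesics}

For \(u\in\cH\) and \(v\in\cE^1\), let \(\lambda_{u,v}:=\xi_{u,v}^\up\), rearranged with respect to \(m_u\).

\begin{lemma}\label{lem:velocity}
For \(u,u'\in\cH\), \(v,v'\in\cE^1\), \(c\in\R\) and \(q\in\cQ\),
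\begin{gather}
        \|\lambda_{u,v}-c\|_1=d_1(u+c,v),\qquad \bar\lambda_{u,v}=E(v)-E(u),\label{eq:law}\\
        \sup\lambda_{0,v}=\sup v,\qquad\inf\lambda_{0,v}=\inf v,\label{eq:extremes}\\
        |\langle q,\lambda_{u,v}\rangle-\langle q,\lambda_{u',v'}\rangle|
        \leq\osc(q)\bigl(d_1(u,u')+d_1(v,v')\bigr).\label{eq:lipschitz}
\end{gather}
\end{lemma}

\begin{proof}
The first identity is (A2) for the pair \((u,v-c)\). Taking \(c\geq\sup(v-u)\) gives the second. It follows that \(\lambda_{0,v}\leq c\) if and only if \(d_1(c,v)=c-E(v)\), that is, if and only if \(v\leq c\). The infimum is treated in the same way. Finally, \eqref{eq:Gamma} gives
\[
        \Gamma_r(\lambda_{u,v})
        =\min_c\bigl[\tfrac12d_1(u+c,v)+(r-\tfrac12)(E(v)-E(u)-c)\bigr].
\]
This is \(1\)-Lipschitz in \(u\) and in \(v\). Integrating against \(dq\) proves \eqref{eq:lipschitz}.
\end{proof}

For \(u\in\cH_{C^2}\), let \(w_u:=-\xi_{u,0}\) be the terminal velocity of the geodesic from \(0\) to \(u\).

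\begin{lemma}\label{lem:terminal}
The map \(u\mapsto w_u\) is locally Lipschitz from \(\cH_{C^2}\) to bounded functions with the supremum norm. If \(u\in\cH\), the rearrangement of \(w_u\) with respect to \(m_u\) is \(\lambda_{0,u}\).
\end{lemma}

\begin{proof}
Let \(u\neq u'\) lie in a small \(C^2\)-ball. For a constant \(C_0\) depending only on the ball, put \(\delta=C_0\|u'-u\|_{C^2}\leq1\). If \(C_0\) is large, then \(v=u+(u'-u)/\delta\) is \(\omega\)-psh and uniformly bounded. The corresponding convex combination of the geodesics from \(u\) and from \(v\) to \(0\) is a subgeodesic from \(u'=(1-\delta)u+\delta v\) to \(0\). Therefore
\[
        \xi_{u',0}\geq(1-\delta)\xi_{u,0}+\delta\,\xi_{v,0}\geq\xi_{u,0}-C\delta,
\]
where we used \(|\xi_{v,0}|\leq\|v\|_\infty\) and \(|\xi_{u,0}|\leq\|u\|_\infty\). Exchanging \(u\) and \(u'\) proves the first claim. For smooth \(u\), (A2) and \eqref{eq:law} give \(\int|w_u-c|\,dm_u=d_1(u,c)=\|\lambda_{0,u}-c\|_1\) for all \(c\). These numbers determine the distribution.
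\end{proof}

A \emph{ray} is a geodesic ray \(\ell=\{u_t\}_{t\geq0}\) in \(\cE^1\) with \(u_0=0\), and braces denote radial slopes. Put \(\lambda_\ell:=\lambda_{0,u_1}\), so that \(\lambda_{0,u_t}=t\lambda_\ell\). By Lemma \ref{lem:velocity}, \eqref{eq:standard} and \eqref{eq:d1J},
\begin{equation}\label{eq:radialJ}
        J\{\ell\}=\sup\lambda_\ell-\bar\lambda_\ell,\qquad
        C^{-1}J\{\ell\}\leq\|\lambda_\ell-\bar\lambda_\ell\|_1\leq CJ\{\ell\}.
\end{equation}
The ray is \emph{nontrivial} if \(J\{\ell\}>0\).

\section{The shifted stability conditions}

\subsection{The coercivity of \(F_q\)}

For \(q\in\cQ\) and \(v\in\cE^1\), define
\[
        F_q(v):=M(v)+\langle q,\lambda_{0,v}\rangle .
\]
This functional is lower semicontinuous, invariant under adding constants, and convex along geodesics issuing from \(0\). Its radial slope is \(F_q\{\ell\}=M\{\ell\}+\langle q,\lambda_\ell\rangle\).

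\begin{lemma}\label{lem:weight}
If \(u\in\cH\) and \(q=S(\omega_u)^\up\), then \(F_q\) is bounded below on \(\cE^1\). In particular, \(F_q\{\ell\}\geq0\) for every ray.
\end{lemma}

\begin{proof}
By (A3), the Hardy--Littlewood inequality and \eqref{eq:lipschitz},
\[
        M(v)\geq M(u)-\langle q,\lambda_{u,v}\rangle
        \geq M(u)-\langle q,\lambda_{0,v}\rangle-\osc(q)\,d_1(0,u).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:coercive}
Let \(\cK\subset\cQ\). Suppose that for every nontrivial ray \(\ell\) there is \(q\in\cK\) with \(F_q\{\ell\}>0\). Then there are \(q_1,\dots,q_k\in\cK\) and \(\delta,C>0\) such that
\[
        \max_iF_{q_i}\geq\delta J-C\qquad\text{on }\cE^1 .
\]
\end{lemma}

\begin{proof}
Choose a sequence \(q_i\in\cK\) such that every element of \(\cK\) is an \(L^1\)-limit of uniformly bounded terms of the sequence. If the conclusion fails, there are \(v_j\in\cE^1_0\) with
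\[
        \max_{i\leq j}F_{q_i}(v_j)\leq j^{-1}d_1(0,v_j)-j .
\]
Since \(F_{q_i}\geq M\geq-C(J+1)\), we have \(d_1(0,v_j)\to\infty\). Along the unit-speed geodesic \(v_{j,t}\) from \(0\) to \(v_j\), convexity gives \(M(v_{j,t})\leq F_{q_i}(v_{j,t})\leq t/j\) for \(i\leq j\). By (A1) and the Arzel\`a--Ascoli theorem, a subsequence converges to a unit-speed ray \(\ell\subset\cE^1_0\), and \(F_{q_i}\{\ell\}\leq0\) for all \(i\). Dominated convergence gives \(F_q\{\ell\}\leq0\) for all \(q\in\cK\), a contradiction.
\end{proof}

\subsection{K\"ahler test configurations and geodesic rays}

As in \cite{MPWN25}, it is enough to use smooth dominating test configurations.

\begin{definition}
A \emph{model} is a compact K\"ahler manifold \(\cX\) with a \(\C^*\)-equivariant modification \(\cX\to X\times\Pj^1\) which is an isomorphism away from the fibre \(\cX_0\) over \(0\). A \emph{K\"ahler test configuration} is a pair \(\cT=(\cX,\cA)\) with \(\cA=\alpha+D\), where \(D\) is an \(\R\)-divisor supported on \(\cX_0\) and \(\cA+c\cX_0\) is K\"ahler for some \(c\). We put
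\[
        M(\cT):=\frac1V\bigl(K_{\cX/\Pj^1}+\cX_{0,\mathrm{red}}-\cX_0\bigr)\cdot\cA^n
        +\frac{s}{(n+1)V}\cA^{n+1}.
\]
\end{definition}

Such a \(\cT\) has an associated ray \(\ell^\cT=\{u_t\}\). With \(t=-\log|z|^2\), where \(z\) is the coordinate on \(\Pj^1\), it differs by a bounded function from the potential of any smooth form in \(\cA\). It satisfies \(M\{\ell^\cT\}=M(\cT)\) \cite[Lemma 4.6 and Theorem 5.6]{SD18}. We define \(\lambda_\cT:=\lambda_{\ell^\cT}\), which is bounded. Changing \(\omega\) moves the ray by a bounded distance, so \eqref{eq:law} shows that \(\lambda_\cT\) depends only on \(\cT\). In the polarized case its distribution is the algebraic Duistermaat--Heckman measure \cite{His16}. Thus \(F_q(\cT)=F_q\{\ell^\cT\}\).

We use the non-Archimedean pluripotential theory of \cite{MP24,MPWN25}. A divisor \(D\) as above defines a piecewise linear (PL) function \(f_D\) on a compact space \(X^\na\). The PL functions of K\"ahler test configurations form \(\cH_\na\). Each element of the finite-energy space \(\cE^1_\na\) is the limit of a decreasing net in \(\cH_\na\), and is maximal at the trivial valuation \(v_0\). For a model \(\cX\), put
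\[
        B_\cX:=K_{\cX/X\times\Pj^1}+\cX_{0,\mathrm{red}}-\cX_0 .
\]
If \(\cX_0\) has simple normal crossing (snc) support, then \(A_\cX:=f_{B_\cX}\) satisfies \(0\leq A_\cX\leq A_X\), where \(A_X\) is the log discrepancy. We have \(A_\cX(v_0)=0\), and \(A_\cX=A_X\) at the valuations defined by the components of \(\cX_0\). The entropy is \(\Ent_\na(\varphi)=\int A_X\MA(\varphi)\); for a K\"ahler test configuration it equals \(V^{-1}B_\cX\cdot\cA^n\). The results we need are the following.

\begin{enumerate}[label=\textup{(N\arabic*)}]
\item Each \(\varphi\in\cE^1_\na\) defines a maximal ray \(\ell_\varphi\), and for a test configuration this is \(\ell^\cT\). The correspondence preserves order in both directions, commutes with adding constants, and satisfies \(E\{\ell_\varphi\}=E_\na(\varphi)\). Every ray with \(M\{\ell\}<\infty\) is some \(\ell_\varphi\), and then \(M_\na(\varphi)\leq M\{\ell\}\) \cite[\S\S5--6]{MP24}.

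\item We have \(\int(\phi-\psi)\MA(\phi)\leq E_\na(\phi)-E_\na(\psi)\leq\int(\phi-\psi)\MA(\psi)\). If each \(\varphi_k\) lies above or below \(\varphi\) and \(E_\na(\varphi_k)\to E_\na(\varphi)\), then \(\varphi_k\to\varphi\) strongly. Both \(\MA\) and \(M_\na-\Ent_\na\) are strongly continuous \cite{MPWN25}.

\item If \(D\) lies on an snc model \(\cX\), the psh envelope \(P(f_D)\) is continuous and psh. Its Monge--Amp\`ere measure is carried by valuations defined by components of \(\cX_0\) at which \(P(f_D)=f_D\) \cite{MPWN25}.

\item If \(D\geq\eta\cX_0\) with \(\eta>0\), then \(\alpha+D\) is big and its non-K\"ahler locus lies in \(\cX_0\). There are models \(p_k:\cX_k\to\cX\) and divisors \(D_k\leq p_k^*D\) on their central fibres such that \(\cA_k=\alpha+D_k\) is K\"ahler and
\[
        \cA_k^{n+1}\longrightarrow\vol(\alpha+D),\qquad
        \cA_k^n\cdot K_{\cX_k/\cX}\longrightarrow0 .
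\]
This is Trusiani's special Fujita approximation \cite[Theorem B and Lemma 3.4]{Tru26b}, in the equivariant form in which it is applied there to big test configurations.
\end{enumerate}

Write \(\lambda_\varphi=\lambda_{\ell_\varphi}\). By (N1) and Lemma \ref{lem:velocity}, \(\lambda_\varphi\) is monotone in \(\varphi\), has mean \(E_\na(\varphi)\), and has the same supremum and infimum as \(\varphi\). Convergence in \(L^1\) would not suffice for Theorem \ref{thm:bounds}, so we prove an approximation result that also controls the tails of \(\lambda_\cT\).

\begin{proposition}\label{prop:approx}
Let \(\ell\) be a ray with \(M\{\ell\}<\infty\). For every \(\eps>0\) there is a K\"ahler test configuration \(\cT\) such that
\[
        M(\cT)\leq M\{\ell\}+\eps,\qquad
        \|\lambda_\cT-\lambda_\ell\|_1\leq\eps,\qquad
        \lambda_\cT\prec\lambda_\ell+\eps\e .
\]
\end{proposition}

\begin{proof}
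We begin with an observation. Let \(\lambda_k\to\lambda\) in \(L^1\) be nondecreasing functions with \(\limsup_k\sup\lambda_k\leq\sup\lambda<\infty\). Suppose that either \(\lambda_k\geq\lambda\) for all \(k\), or \(\liminf_k\inf\lambda_k\geq\inf\lambda>-\infty\). Then
\begin{equation}\label{eq:tails}
        \lambda_k\prec\lambda+o(1)\,\e .
\end{equation}
Indeed, \(\Gamma_r(\lambda_k)\to\Gamma_r(\lambda)\) uniformly, so only the endpoints matter. We have \(\Gamma_r(\lambda_k)\leq(1-r)(\sup\lambda_k-\bar\lambda_k)\), while \(\Gamma_r(\lambda)/(1-r)\to\sup\lambda-\bar\lambda\) as \(r\to1\). In the second case the same argument applies at \(r=0\). In the first case \(\Gamma_r(\lambda_k)-\Gamma_r(\lambda)\leq r(\bar\lambda_k-\bar\lambda)\).

By (N1), \(\ell=\ell_\varphi\) with \(M_\na(\varphi)\leq M\{\ell\}\). It suffices to approximate \(\varphi\) by envelopes of PL functions, and then each such envelope by elements of \(\cH_\na\), in the sense of the three stated inequalities.

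\emph{Step 1.} Given \(\eta>0\), monotone convergence provides \(\psi\in\cH_\na\) with
\[
        \psi\geq\varphi,\qquad\int(\psi-\varphi)\MA(\varphi)\leq\eta^2,\qquad
        \psi(v_0)\leq\varphi(v_0)+\eta .
\]
Choose an snc model \(\cX\) on which \(\psi\) is defined, and put \(\phi=P(\psi+\eta A_\cX)\). Then \(\phi\geq\psi\geq\varphi\) and \(\sup\phi\leq\sup\varphi+\eta\). By (N3) and (N2),
\[
\begin{split}
        \eta\Ent_\na(\phi)=\int(\phi-\psi)\MA(\phi)
        &\leq E_\na(\phi)-E_\na(\varphi)\\
        &\leq\int(\phi-\varphi)\MA(\varphi)\leq\eta^2+\eta\Ent_\na(\varphi).
\end{split}
\]
As \(\eta\to0\), we obtain \(E_\na(\phi)\to E_\na(\varphi)\), hence \(\lambda_\phi\to\lambda_\varphi\) in \(L^1\), and \(\limsup M_\na(\phi)\leq M_\na(\varphi)\). The first case of \eqref{eq:tails} applies.

\emph{Step 2.} We first relate the sign of \(f_D\in\cH_\na\) to the positivity of \(\alpha+D\). If \(\alpha+D\) is K\"ahler, then \(f_D\geq0\). For the potential of an \(S^1\)-invariant K\"ahler form in this class is convex in \(t\in\R\) and bounded as \(t\to-\infty\). It is therefore nondecreasing, and the associated ray is bounded below. Conversely, if \(f_D\geq0\), the associated ray is nonnegative. Extending it by \(0\) for \(t\leq0\) gives a positive current with bounded potentials in \(\alpha+D\), so this class is nef.

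Now let \(\phi=P(f_D)\), with \(D\) on an snc model \(\cX\). Given \(\eta>0\), add a constant so that \(\min f_D=\eta\). Then also \(\min\phi=\eta\). By Dini's theorem, \(\phi\) is a uniform limit of functions \(f_{D'}\in\cH_\na\) with \(0\leq f_{D'}\leq f_D\). Since \(\alpha+D'\) is nef, \((\alpha+D')^{n+1}\leq\vol(\alpha+D)\), and hence
\[
        (n+1)VE_\na(\phi)\leq\vol(\alpha+D).
\]
Apply (N4) and put \(\varphi_k=f_{D_k}\). Then \(0\leq\varphi_k\leq\phi\), and the last inequality forces \(E_\na(\varphi_k)\to E_\na(\phi)\). The reduced central fibre of \(\cX_k\) is at most \(p_k^*\cX_{0,\mathrm{red}}\), so \(B_{\cX_k}\leq K_{\cX_k/\cX}+p_k^*B_\cX\). Therefore
\[
        \Ent_\na(\varphi_k)
        \leq V^{-1}\cA_k^n\cdot K_{\cX_k/\cX}+\int A_\cX\MA(\varphi_k)
        \longrightarrow\int A_\cX\MA(\phi)=\Ent_\na(\phi).
\]
Thus \(\limsup M_\na(\varphi_k)\leq M_\na(\phi)\), \(\lambda_{\varphi_k}\to\lambda_\phi\) in \(L^1\), and \(\inf\phi-\eta\leq\varphi_k\leq\phi\). Undo the translation, let \(\eta\to0\), and take a diagonal sequence. The second case of \eqref{eq:tails} completes the proof.
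\end{proof}

\begin{proposition}\label{prop:rays}
Let \(q\in\cQ\). Then \((X,\alpha)\) is uniformly \(q\)-stable if and only if \(F_q\{\ell\}>0\) for every nontrivial ray \(\ell\).
\end{proposition}

\begin{proof}
If \(F_q\{\ell\}>0\) on nontrivial rays, Lemma \ref{lem:coercive} gives \(F_q\geq\delta J-C\), and we take slopes along \(\ell^\cT\). Conversely, by \eqref{eq:radialJ}, uniform \(q\)-stability gives \(F_q(\cT)\geq\delta'\|\lambda_\cT-\bar\lambda_\cT\|_1\). Proposition \ref{prop:approx} extends this inequality to every ray with finite Mabuchi slope. On the other rays \(F_q\{\ell\}=+\infty\).
\end{proof}

\begin{remark}
If \(\alpha=c_1(L)\), we may approximate \(D\) by rational divisors. Then \(M(\cT)\) converges and \(\lambda_\cT\) converges uniformly. Hence all our criteria can be tested on ample algebraic test configurations. By normalized base change \cite[\S7]{BHJ17}, one may then replace \(M\) by the Donaldson--Futaki invariant.
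\end{remark}

\section{K\"ahler metrics with majorized scalar curvature}

\subsection{The existence theorem}

The following result is the main analytic step.

\begin{theorem}\label{thm:existence}
Let \(\cK\subset\cQ\) be convex. Suppose that for every nontrivial ray \(\ell\) there is \(q\in\cK\) with \(F_q\{\ell\}>0\). Then for every \(\eps>0\) there are \(q\in\cK\) and a K\"ahler form \(\omega'\in\alpha\) such that \(S(\omega')\prec q+\eps\e\).
\end{theorem}

Fix \(\eps\), and let \(q_1,\dots,q_k\) be given by Lemma \ref{lem:coercive}. We first construct the right-hand side of our equation.

\begin{lemma}\label{lem:selection}
There is a continuous map \(G:\cH_{C^2}\to C^\infty(X)\) such that, for every \(u\), with rearrangements taken with respect to \(m_u\):
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\int_XG(u)\,dm_u=0\) and \(\|G(u)\|_\infty\leq\max_i\osc(q_i)\);
\item \(G(u)\prec q+\eps\e\) for some convex combination \(q\) of the \(q_i\);
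\item \(\int_XG(u)w_u\,dm_u\geq\max_i\langle q_i,w_u^\up\rangle-1\).
\end{enumerate}
\end{lemma}

\begin{proof}
Fix \(u\), and choose \(i\) attaining the maximum in (iii). There is a rearrangement \(g_0\) of \(q_i-s\) on \((X,m_u)\) with \(\int g_0w_u\,dm_u=\langle q_i,w_u^\up\rangle\). For a finite smooth partition of unity \(\{\psi_j\}\) on \(X\), put
\[
        g=\sum_j\psi_j\,\frac{\int\psi_jg_0\,dm_u}{\int\psi_j\,dm_u}.
\]
The operator \(g_0\mapsto g\) is positive, preserves constants and preserves integrals. Hence the smooth function \(g\) has mean zero, \(g\prec q_i\), and \(\osc(g)\leq\osc(q_i)\). As the diameters of the supports of the \(\psi_j\) tend to zero, \(g\to g_0\) in \(L^1\). We can thus arrange that \(\int gw_u\,dm_u\geq\langle q_i,w_u^\up\rangle-\frac12\).

For \(v\) near \(u\), put \(g_v=g-\int g\,dm_v\). It satisfies (i) at \(v\), and it satisfies (iii) at \(v\) by Lemma \ref{lem:terminal}. Since \(X\) is connected and \(g\) is continuous, the rearrangement of \(g\) with respect to \(m_u\) is uniformly continuous. The density of \(m_v\) with respect to \(m_u\) tends uniformly to \(1\), so the rearrangement of \(g_v\) with respect to \(m_v\) converges uniformly to that of \(g\) as \(v\to u\). By \eqref{eq:sandwich}, \(g_v\prec q_i+\eps\e\) for \(v\) near \(u\).

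We have defined \(G\) near each point. At a fixed potential, conditions (i)--(iii) are preserved by convex combinations. A locally finite continuous partition of unity on the metric space \(\cH_{C^2}\) now gives the global map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Choose \(\Lambda>0\) such that \(\chi=\Ric(\omega)+\Lambda\omega\) is K\"ahler. Then \(\bar\chi=s+n\Lambda\). Fix \(0<\gamma<1\), and let \(\mathcal B\) be the Banach space of \(C^{3,\gamma}\) functions with \(m_\omega\)-mean zero. For \(H\in\mathcal B\), the Aubin--Yau theorem gives a unique \(u\in C^{5,\gamma}\cap\cH_{C^2}\) with
\[
        \omega_u^n=e^{\Lambda u+H}\omega^n .
\]
It depends continuously on \(H\). On bounded subsets of \(\mathcal B\), \(u\) is bounded in \(C^{5,\gamma}\) and \(\omega_u\) is uniformly positive. Define \(T(H)\in\mathcal B\) by
\[
        \Delta_uT(H)=\tr_u\chi-\bar\chi-G(u),
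\]
which is solvable because the right-hand side has \(m_u\)-mean zero. When \(H\) is bounded, \(u\) stays in a compact subset of \(\cH_{C^2}\), so \(G(u)\) is bounded in \(C^\infty\). By the Schauder estimates, \(T\) is continuous and compact.

Suppose that \(H=\tau T(H)\) with \(0\leq\tau\leq1\). Since \(G(u)\) is smooth, bootstrapping shows that \(H\) and \(u\) are smooth. The Monge--Amp\`ere equation gives \(S(\omega_u)-s=\tr_u\chi-\bar\chi-\Delta_uH\), and hence
\begin{equation}\label{eq:path}
        S(\omega_u)-s=(1-\tau)(\tr_u\chi-\bar\chi)+\tau G(u).
\end{equation}
Apply (A3) with \(v=0\) and \(\kappa=1-\tau\). Using Lemma \ref{lem:selection}(iii) and Lemma \ref{lem:terminal}, we find
\[
        -M(u)-(1-\tau)\cJ_\chi(u)\geq\tau\int_XG(u)w_u\,dm_u
        \geq\tau\max_i\langle q_i,\lambda_{0,u}\rangle-1 .
\]
Equivalently,
\begin{equation}\label{eq:apriori}
        (1-\tau)(M+\cJ_\chi)(u)+\tau\max_iF_{q_i}(u)\leq1 .
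\end{equation}
Now \(M+\cJ_\chi=\Ent+\Lambda\cJ_\omega\geq\Lambda J/n\), and \(\max_iF_{q_i}\geq\delta J-C\). Thus \(J(u)\) is bounded independently of \(\tau\). Since \(F_{q_i}\geq M\), \eqref{eq:apriori} and \eqref{eq:standard} then bound \(\Ent(u)\).

The functions \(G(u)\) are uniformly bounded, so (A4) applies to \eqref{eq:path}. It bounds \(u-\sup u\) in \(C^{3,\gamma}\) and \(\log(\omega_u^n/\omega^n)=\Lambda u+H\) in \(C^0\). As \(H\) has mean zero, \(u\) and \(H\) are bounded. Consequently \(u\) lies in a fixed compact subset of \(\cH_{C^2}\), and \(G(u)\) is bounded in \(C^\infty\). The Schauder estimate for \(\Delta_uH=\tau(\tr_u\chi-\bar\chi-G(u))\) bounds \(H\) in \(\mathcal B\).

By the Leray--Schauder theorem \cite[Theorem 11.3]{GT01}, \(T\) has a fixed point. For this point \eqref{eq:path} reads \(S(\omega_u)-s=G(u)\), and Lemma \ref{lem:selection}(ii) finishes the proof.
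\end{proof}

\subsection{Optimal bounds}

Let \(\cQ_0\) be the cone of bounded nondecreasing functions on \((0,1)\) with mean zero. Let \(\nu:\cQ_0\to[0,\infty)\) be sublinear and monotone for \(\prec\), with \(\nu(\e)>0\). For integrable nondecreasing \(\lambda\), put
\[
        \nu^\vee(\lambda):=\sup\{\langle g,\lambda\rangle: g\in\cQ_0,\ \nu(g)\leq1\}.
\]
This is homogeneous, monotone for \(\prec\), and positive when \(\lambda\) is nonconstant. By \eqref{eq:sandwich}, \(\nu(g)\geq\frac12\nu(\e)\|g\|_1\), so \(\nu^\vee(\lambda)\) is finite when \(\lambda\) is bounded.

\begin{theorem}\label{thm:duality}
For every such \(\nu\),
\[
        \inf_{\omega'\in\alpha}\nu\bigl(S(\omega')^\up-s\bigr)
        =\sup_{J(\cT)>0}\frac{\max\{-M(\cT),0\}}{\nu^\vee(\lambda_\cT)} .
\]
\end{theorem}

\begin{proof}
Let \(R_0\) be the right-hand side. Lemma \ref{lem:weight} gives \(-M(\cT)\leq\nu(S(\omega')^\up-s)\,\nu^\vee(\lambda_\cT)\), so the left-hand side is at least \(R_0\).

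Conversely, let \(R>R_0\), and let \(\ell\) be a nontrivial ray. We claim that
\begin{equation}\label{eq:gauge-rays}
        M\{\ell\}+R\,\nu^\vee(\lambda_\ell)>0 .
\end{equation}
We may assume that both terms are finite. By \eqref{eq:sandwich}, the test configurations of Proposition \ref{prop:approx} satisfy \(\lambda_\cT\prec(1+C_\ell\eps)\lambda_\ell\). Hence
\[
        0\leq M(\cT)+R_0\nu^\vee(\lambda_\cT)
        \leq M\{\ell\}+\eps+R_0(1+C_\ell\eps)\nu^\vee(\lambda_\ell).
\]
Letting \(\eps\to0\) proves \eqref{eq:gauge-rays}. Theorem \ref{thm:existence} therefore applies to \(\cK=\{s+g:\nu(g)\leq R\}\). It gives metrics with \(\nu(S(\omega')^\up-s)\leq R+\eps\nu(\e)\) for every \(\eps>0\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
Take \(\nu(g)\) to be \(-\inf g\), \(\sup g\), \(\|g\|_p\) or \(\min_c\|g-c\|_p\). These are monotone for majorization by the Hardy--Littlewood--P\'olya theorem. By the Hardy--Littlewood inequality, the monotonicity of \(g\) can be dropped in the definition of \(\nu^\vee\). In the first two cases \(\nu(g)\leq1\) says that \(1+g\), respectively \(1-g\), is a probability density, which gives \(J\) and \(J^-\). The other two cases are the duality between functions of mean zero and functions modulo constants.
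\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
Both existence criteria follow from the first two rows of Table \ref{tab:dual}. It remains to compare \(a_0:=\sup_{\omega'}\min S(\omega')\leq s\) with
\[
        \sigma(X,\alpha)=s+\sup_{\beta>0}\inf_{J(\cT)>0}\frac{M^\beta(\cT)}{J(\cT)},
\]
where \(M^\beta\leq M\) is the quantized Mabuchi functional. The first row gives \(\min\{\sigma,s\}\leq a_0\). If \(a<a_0\), choose a metric with \(S\geq a'>a\). Lemma \ref{lem:weight} and \eqref{eq:extremes} show that \(M(v)+(s-a')(\sup v-E(v))\) is bounded below. By \eqref{eq:standard}, \(M+(s-a)J\) is coercive. So is \(M^\beta+(s-a)J\) for large \(\beta\), by \cite[Proposition 3.2]{Sha26b}. Hence \(\sigma\geq a\).
\end{proof}

\section{Prescribing the scalar curvature}

\subsection{Weak perturbations of the scalar curvature}

In this subsection \(\omega\) is an arbitrary K\"ahler form in \(\alpha\). For \(u\in C^3\cap\cH_{C^2}\), define \(C^1\) vector fields \(Y_t\) by \(\iota_{Y_t}\omega_{tu}=-d^cu\), and let \(\phi_u\) be the time-one map of their flow. Moser's argument gives \(\phi_u^*\omega_u=\omega\). For smooth \(u\) we have the standard expansion \cite{Don97}
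\begin{equation}\label{eq:linearization}
        S(\omega_{tu})\circ\phi_{tu}=S(\omega)-t\cL u+O(t^2)\qquad\text{in }C^0 .
\end{equation}
Here \(\cL\) is a positive multiple of the real Lichnerowicz operator. It is elliptic of order four and self-adjoint, and its kernel consists of the Killing potentials.

\begin{lemma}\label{lem:mixing}
Let \(f,g\) be bounded functions on \((X,m_\omega)\) with the same mean. If \(g^\up=f^\up\), then \(g\) is an \(L^1\)-limit of functions \(f\circ\Psi\) with \(\Psi\) Hamiltonian. If \(g\prec f\), then \(g\) is a weak limit of such functions.
\end{lemma}

\begin{proof}
Katok's Basic Lemma \cite{Kat73} (see also \cite[Lemma 2.4]{OW05}) states the following. Given finite measurable partitions \(\{A_i\}\) and \(\{B_i\}\) of \(X\) with \(m_\omega(A_i)=m_\omega(B_i)\), there are Hamiltonian diffeomorphisms \(\Psi\) making all the measures \(m_\omega(\Psi(A_i)\triangle B_i)\) arbitrarily small. Applying it to the preimages of short intervals under \(g\) and \(f\) proves the first claim. The second follows, because on a nonatomic space the weak closure of the rearrangements of \(f\) consists of all \(g\prec f\) with the same mean \cite{Ryf65,ATL89}.
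\end{proof}

\begin{lemma}\label{lem:generic}
There is \(u\in C^\infty(X)\) such that, for all small \(t\neq0\), no nonzero holomorphic vector field preserves \(\omega_{tu}\). This property of a K\"ahler form is \(C^1\)-open, and it excludes nonconstant Killing potentials.
\end{lemma}

\begin{proof}
The space \(\mathfrak h\) of real holomorphic vector fields is finite-dimensional, and a nonzero element is nonzero on a dense set. By prescribing \(du\) at finitely many points, we find \(u\) such that \(Z\mapsto Z(u)\) is injective on \(\mathfrak h\). If \(L_Zdd^cu=dd^c(Z(u))=0\), then \(Z(u)\) is constant and vanishes at a maximum of \(u\), so \(Z=0\). Hence \(Z\mapsto L_Z\omega+tL_Zdd^cu\) is injective for all but finitely many \(t\). Injectivity on \(\mathfrak h\) is an open condition, and the Hamiltonian field of a Killing potential preserves the form.
\end{proof}

The next proposition solves the prescribed scalar curvature equation when the target is close to \(S(\omega)\) only weakly. This is possible because the equation has divergence form.

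\begin{proposition}\label{prop:weak}
Suppose that \(\omega\) has no nonconstant Killing potential. Let \(f_k\) be uniformly bounded smooth functions of mean \(s\) converging weakly to \(S:=S(\omega)\). For large \(k\) there is \(u_k\in\cH\) with \(S(\omega_{u_k})\circ\phi_{u_k}=f_k\), and \(u_k\to0\) in \(C^3\).
\end{proposition}

\begin{proof}
Fix \(p>2n\). On functions of mean zero, \(\cL\) is an isomorphism \(W^{4,p}\to L^p\) and \(W^{3,p}\to W^{-1,p}\). By compactness of the embedding \(L^p\subset W^{-1,p}\), we have \(f_k\to S\) in \(W^{-1,p}\). For \(u\in W^{4,p}\) small in \(C^3\), put
\[
        \rho_u=\omega_u^n/\omega^n,\qquad\Sigma(u)=\rho_uS(\omega_u),\qquad
        P_ug=\rho_u\cdot(g\circ\phi_u^{-1}).
\]
For a test function \(\psi\), we have \(\int\psi\,P_ug\,dm_\omega=\int(\psi\circ\phi_u)g\,dm_\omega\). The maps \(\phi_u\) are uniformly bi-Lipschitz, so \(P_u\) preserves means and
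\begin{equation}\label{eq:transport}
        \|P_ug\|_\infty\leq2\|g\|_\infty,\qquad
        \|P_ug\|_{W^{-1,p}}\leq C\|g\|_{W^{-1,p}} .
\end{equation}
We must solve \(\Sigma(u)=P_uf_k\). By \eqref{eq:linearization}, the linear part of \(\Sigma(u)-P_uS\) is \(-\cL u\). The remainder \(\mathcal R(u):=\Sigma(u)-P_uS+\cL u\) has mean zero, and we claim that
\begin{equation}\label{eq:remainder}
        \|\mathcal R(u)\|_{W^{-1,p}}\leq C\|u\|_{W^{3,p}}^2,\qquad
        \|\mathcal R(u)\|_{L^p}\leq C\|u\|_{C^3}\|u\|_{W^{4,p}} .
\end{equation}
Indeed, \(\|Y_t\|_{C^1}\leq C\|u\|_{C^2}\) and \(\|Y_t-Y_0\|_{C^0}\leq C\|u\|_{C^2}^2\). Taylor's formula therefore gives
\[
        P_uS=S+S\Delta_0u-Y_0(S)+O(\|u\|_{C^2}^2)
\]
uniformly on \(X\). On the other hand,
\[
        \Sigma(u)\,\omega^n
        =n\Ric(\omega)\wedge\omega_u^{n-1}-n\,dd^c\bigl(\log\rho_u\cdot\omega_u^{n-1}\bigr).
\]
So the nonlinear part of \(\Sigma(u)\) is a fixed linear operator of order two applied to \(b(dd^cu)\), where \(b\) is a smooth fibre map vanishing to second order at \(0\). The chain rule gives
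\[
        \|b(dd^cu)\|_{W^{1,p}}\leq C\|u\|_{C^2}\|u\|_{W^{3,p}},\qquad
        \|b(dd^cu)\|_{W^{2,p}}\leq C\|u\|_{C^3}\|u\|_{W^{4,p}} .
\]
Since \(W^{3,p}\subset C^2\), this proves \eqref{eq:remainder}.

Our equation says that \(u\) is a fixed point of
\[
        T_k(u):=\cL^{-1}\bigl(\mathcal R(u)-P_u(f_k-S)\bigr).
\]
Consider the convex set
\[
        \mathcal C=\Bigl\{u:\int u\,dm_\omega=0,\ \|u\|_{W^{4,p}}\leq C_0,\ \|u\|_{W^{3,p}}\leq\eta\Bigr\}.
\]
It is compact in \(C^3\), and \(\omega(\eta):=\sup_{\mathcal C}\|u\|_{C^3}\) tends to \(0\) with \(\eta\) when \(C_0\) is fixed. For \(u\in\mathcal C\), \eqref{eq:transport} and \eqref{eq:remainder} give
\[
        \|T_k(u)\|_{W^{4,p}}\leq C\bigl(\omega(\eta)C_0+1\bigr),\qquad
        \|T_k(u)\|_{W^{3,p}}\leq C\bigl(\eta^2+\|f_k-S\|_{W^{-1,p}}\bigr).
\]
Choose \(C_0=2C\), then \(\eta\) small, and then \(k\) large. We obtain \(T_k(\mathcal C)\subset\mathcal C\). On \(\mathcal C\) the \(C^3\) and \(W^{3,p}\) topologies agree, and the formulas above show that \(T_k\) is continuous. Schauder's theorem gives a fixed point \(u_k\). Since \(\eta\) is arbitrarily small, we may take \(u_k\to0\) in \(C^3\).

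It remains to prove smoothness. The solution \(u=u_k\) satisfies
\[
        \Delta_u\log\rho_u=\tr_u\Ric(\omega)-f_k\circ\phi_u^{-1}.
\]
If \(u\in C^j\) with \(j\geq3\), the coefficients and the right-hand side are \(C^{j-2}\). Hence \(\log\rho_u\in C^{j-1,\gamma}\) for \(\gamma<1\), and Schauder theory for the Monge--Amp\`ere equation gives \(u\in C^{j+1,\gamma}\).
\end{proof}

\subsection{The image of the moment map}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i). By \eqref{eq:pairing-bounds} and \eqref{eq:radialJ}, \((X,\alpha)\) is uniformly \(q_\theta\)-stable for \(q_\theta=s+\theta(q-s)\) and some \(\theta\in(0,1)\). Since \(q\) is nonconstant, \eqref{eq:sandwich} provides \(\eps>0\) with \(q_\theta+2\eps\e\prec q\). Proposition \ref{prop:rays} and Theorem \ref{thm:existence} give a K\"ahler form \(\omega_1\in\alpha\) with \(S(\omega_1)\prec q_\theta+\eps\e\). Perturb it as in Lemma \ref{lem:generic}. By \eqref{eq:linearization} and \eqref{eq:sandwich}, we may assume that no nonzero holomorphic vector field preserves \(\omega_1\) and that \(S(\omega_1)\prec q\).

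Let \(\Theta\) be a Moser diffeomorphism with \(\Theta^*\omega_1=\omega\). The function \(f_1=f\circ\Theta^{-1}\) has rearrangement \(q\) with respect to \(m_{\omega_1}\). By Lemma \ref{lem:mixing}, there are Hamiltonian diffeomorphisms \(\Psi_k\) of \((X,\omega_1)\) such that \(f_1\circ\Psi_k\) converges weakly to \(S(\omega_1)\). For large \(k\), Proposition \ref{prop:weak} gives a K\"ahler form \(\omega'\) and a Moser diffeomorphism \(\phi\) with
\[
        \phi^*\omega'=\omega_1,\qquad S(\omega')\circ\phi=f_1\circ\Psi_k .
\]
Then \(\omega'\) realizes \(f\) through \(\Phi=\phi\circ\Psi_k^{-1}\circ\Theta\). As \(\omega'\) is \(C^1\)-close to \(\omega_1\), it has no nonconstant Killing potential. This proves (ii), and (ii) clearly implies (iii).

Finally, suppose that \(\omega'\) realizes \(f\) and that (i) fails. We show that \(\omega'\) is aligned. Write \(S=S(\omega')\) and \(m=m_{\omega'}\), and let \(\cL\) be the operator of \(\omega'\). By Proposition \ref{prop:rays}, there is a nontrivial ray with \(F_q\{\ell\}\leq0\). The functional
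\[
        N(g):=\langle g^\up,\lambda_\ell\rangle,\qquad g\in C^0(X),
\]
is sublinear and continuous, and \(N(S)>0\) by \eqref{eq:pairing-bounds}. For every K\"ahler form \(\omega''\in\alpha\), Lemma \ref{lem:weight} gives
\[
        \langle S(\omega'')^\up,\lambda_\ell\rangle\geq-M\{\ell\}\geq N(S).
\]
By \eqref{eq:linearization}, \(N(S-t\cL u)\geq N(S)-O(t^2)\) for every smooth \(u\). Convexity then shows that \(N\geq N(S)\) on the affine space \(S+\cL(C^\infty)\).

Separate this affine space from the nonempty open convex set \(\{N<N(S)\}\). The Hahn--Banach theorem gives a nonzero signed measure annihilating \(\cL(C^\infty)\). By elliptic regularity it equals \(hm\) for a Killing potential \(h\), and
\[
        \int_Xgh\,dm\leq\int_XSh\,dm\qquad\text{whenever }N(g)\leq N(S).
\]
Taking \(g=S+c\) shows that \(\bar h=0\), so \(h\) is nonconstant. Taking \(g=S\circ\Psi\) with \(\Psi\) Hamiltonian and using Lemma \ref{lem:mixing}, we see that the inequality holds for every rearrangement \(g\) of \(S\). If \(h(x)<h(y)\) and \(S(x)>S(y)\), exchanging small neighbourhoods of \(x\) and \(y\) of equal measure would increase the integral. Thus \(\omega'\) is aligned.
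\end{proof}

\begin{remark}\label{rem:aligned}
Suppose that \(\omega'\) is aligned with \(h\), and put \(q=S(\omega')^\up\). The gradient flow of \(h\) generates a smooth nontrivial ray from \(\omega'\) with initial velocity \(h\). Its Mabuchi slope is the Futaki invariant \(-\int(S(\omega')-s)h\,dm_{\omega'}=-\langle q,h^\up\rangle\). By Proposition \ref{prop:rays}, \((X,\alpha)\) is not uniformly \(q\)-stable.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:closure}]
If realized functions converge uniformly to \(f\), their rearrangements converge uniformly to \(f^\up\), and Lemma \ref{lem:weight} gives \(f^\up\)-semistability. Conversely, suppose that \(f\) is nonconstant and \((X,\alpha)\) is \(f^\up\)-semistable. By \eqref{eq:pairing-bounds} and \eqref{eq:radialJ}, Theorem \ref{thm:main} applies to \(s+\theta(f-s)\) for every \(\theta>1\), and we let \(\theta\to1\). If \((X,\alpha)\) is \(K\)-semistable, the same inequalities give uniform \(q\)-stability for every nonconstant \(q\in\cQ\). So every nonconstant function of mean \(s\) is realized. Such functions accumulate at the constant \(s\), which proves the remaining assertions.
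\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KW}]
Let \(r_0=(b-s)/(b-a)\), and let \(q\in\cQ\) equal \(a\) on \((0,r_0)\) and \(b\) on \((r_0,1)\). Then
\[
        \Gamma_r(q)=\min\{(s-a)r,\ (b-s)(1-r)\},\qquad
        \langle q,\lambda\rangle=(b-a)\Gamma_{r_0}(\lambda).
\]
By \eqref{eq:Gamma}, condition (ii) is uniform \(q\)-stability.

Assume (i), and let \(S\) be the scalar curvature in question. Then \(S\prec\theta q\) for some \(\theta<1\). Lemma \ref{lem:weight} gives \(F_q(\cT)\geq(1-\theta)\langle q,\lambda_\cT\rangle\), and (ii) follows from \eqref{eq:pairing-bounds} and \eqref{eq:radialJ}.

Assume (ii), and let \(f\) be as in (iv). For small \(\eta>0\), choose a smooth positive probability measure \(\mu\) with \(\int f\,d\mu=s\) which gives mass at least \(1-\eta\) to \(\{f<a+\eta\}\cup\{f>b-\eta\}\). As \(\eta\to0\), the masses of these two sets tend to \(r_0\) and \(1-r_0\). With respect to \(\mu\), we therefore have
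\[
\begin{aligned}
        \Gamma_r(f)&\geq(s-a-\eta)r&&\text{for }r\leq r_0-o(1),\\
        \Gamma_r(f)&\geq(b-s-\eta)(1-r)&&\text{for }r\geq r_0+o(1).
\end{aligned}
\]
Concavity in \(r\) gives \((1-o(1))q\prec f\). Hence \((X,\alpha)\) is uniformly \(f^\up\)-stable when \(\eta\) is small. By Yau's theorem, \(\mu=m_{\omega_1}\) for a K\"ahler form \(\omega_1\in\alpha\). Theorem \ref{thm:main}, with reference form \(\omega_1\), proves (iv). Clearly (iv) implies (iii).

Finally, let \(\omega\) be as in (iii), and put \(S=S(\omega)\). The open set \(U=\{a<S<b\}\) is nonempty because \(X\) is connected. A Killing potential vanishing on \(U\) vanishes identically, since its gradient is holomorphic. We can thus choose \(\psi\in C_c^\infty(U)\) such that \(s-S+\psi\) is orthogonal to \(\ker\cL\), and solve \(-\cL u=s-S+\psi\). By \eqref{eq:linearization},
\[
        S(\omega_{tu})\circ\phi_{tu}=(1-t)S+ts+t\psi+O(t^2).
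\]
For small \(t>0\) the right-hand side takes values in \((a,b)\), both on the support of \(\psi\) and off it. This proves (i).
\end{proof}

\begin{thebibliography}{BBEGZ19}
\footnotesize

\bibitem[ATL89]{ATL89} A. Alvino, G. Trombetti and P.-L. Lions, \emph{On optimization problems with prescribed rearrangements}, Nonlinear Anal. 13 (1989).

\bibitem[BB17]{BB17} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).

\bibitem[BBEGZ19]{BBEGZ19} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[BDL17]{BDL17} R. Berman, T. Darvas and C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).

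\bibitem[BDL20]{BDL20} R. Berman, T. Darvas and C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[BFR93]{BFR93} A. Bloch, H. Flaschka and T. Ratiu, \emph{A Schur--Horn--Kostant convexity theorem for the diffeomorphism group of the annulus}, Invent. Math. 113 (1993).

\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem[BJ25]{BJ25} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint, 2025.

\bibitem[CC21]{CC21} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics, I and II}, J. Amer. Math. Soc. 34 (2021).

\bibitem[Dar15]{Dar15} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).

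\bibitem[DZ25]{DZ25} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.

\bibitem[DZ26]{DZ26} T. Darvas and K. Zhang, \emph{Understanding entropy using Aubin--Yau deformations}, arXiv:2610.21198.

\bibitem[Don97]{Don97} S. K. Donaldson, \emph{Remarks on gauge theory, complex geometry and 4-manifold topology}, Fields Medallists' Lectures, World Scientific, 1997.

\bibitem[Don05]{Don05} S. K. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).

\bibitem[Fuj92]{Fuj92} A. Fujiki, \emph{Moduli space of polarized algebraic manifolds and K\"ahler metrics}, Sugaku Expositions 5 (1992).

\bibitem[GT01]{GT01} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Hir25]{Hir25} H. Hirai, \emph{Generalized gradient flows in Hadamard manifolds and convex optimization on entanglement polytopes}, preprint, 2025.

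\bibitem[His16]{His16} T. Hisamoto, \emph{On the limit of spectral measures associated to a test configuration of a polarized K\"ahler manifold}, J. Reine Angew. Math. 713 (2016).

\bibitem[His26]{His26} T. Hisamoto, \emph{Lower bound of the Calabi functional and non-Archimedean K-energy}, arXiv:2611.11938.

\bibitem[Kat73]{Kat73} A. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem[KW75a]{KW75a} J. Kazdan and F. Warner, \emph{Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures}, Ann. of Math. 101 (1975).

\bibitem[KW75b]{KW75b} J. Kazdan and F. Warner, \emph{A direct approach to the determination of Gaussian and scalar curvature functions}, Invent. Math. 28 (1975).

\bibitem[Kir84]{Kir84} F. Kirwan, \emph{Convexity properties of the moment mapping, III}, Invent. Math. 77 (1984).

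\bibitem[Lem22]{Lem22} L. Lempert, \emph{The principle of least action in the space of K\"ahler potentials}, Math. Res. Lett. 29 (2022).

\bibitem[Li22]{Li22} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[LW26]{LW26} H. Li and B. Wang, \emph{Calabi-energy sublevels, K-stability and Calabi flow}, arXiv:2611.14189.

\bibitem[Liu26]{Liu26} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, preprint, 2026.

\bibitem[MP24]{MP24} P. Mesquita-Piccione, \emph{A non-Archimedean theory of complex spaces and the cscK problem}, arXiv:2409.06221.

\bibitem[MPWN25]{MPWN25} P. Mesquita-Piccione and D. Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi--Yau theorem with applications to the cscK problem}, arXiv:2509.09442.

\bibitem[OW05]{OW05} Y. Ostrover and R. Wagner, \emph{On the extremality of Hofer's metric on the group of Hamiltonian diffeomorphisms}, arXiv:math/0501143.

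\bibitem[Ryf65]{Ryf65} J. Ryff, \emph{Orbits of \(L^1\)-functions under doubly stochastic transformations}, Trans. Amer. Math. Soc. 117 (1965).

\bibitem[Sha26a]{Sha26a} Z. Sha, \emph{A variational characterization of positive scalar curvature K\"ahler metrics}, arXiv:2608.20023.

\bibitem[Sha26b]{Sha26b} Z. Sha, \emph{Positive scalar curvature K\"ahler metrics and shifted \(K\)-stability}, arXiv:2608.20030.

\bibitem[SW26]{SW26} Z. Sha and J. Wang, \emph{Scalar curvature on K\"ahler blow-ups and systolic inequalities}, arXiv:2608.27433.

\bibitem[SD18]{SD18} Z. Sj\"ostr\"om Dyrefelt, \emph{K-semistability of cscK manifolds with transcendental cohomology class}, J. Geom. Anal. 28 (2018); arXiv:1601.07659.

\bibitem[TZ26]{TZ26} G. Tian and K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.

\bibitem[Tru26a]{Tru26a} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

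\bibitem[Tru26b]{Tru26b} A. Trusiani, \emph{On the transcendental Yau--Tian--Donaldson conjecture}, arXiv:2609.31089.

\bibitem[Xia21]{Xia21} M. Xia, \emph{On sharp lower bounds for Calabi-type functionals and destabilizing properties of gradient flows}, Anal. PDE 14 (2021).

\bibitem[Zha26]{Zha26} K. Zhang, \emph{The optimal destabilizing ray of K-energy}, arXiv:2612.02007.

\end{thebibliography}

\end{document}
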